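\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\hull}[1]{\langle #1\rangle}
\newcommand{\tmu}{\widetilde\mu}

\title[Local Hyperplane Zeros and Rigidity]{A Local Hyperplane Zeros Theorem and the Rigidity of Real Analytic Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{expanding map, real analytic set, ergodic measure, nilmanifold, horseshoe, Liv\v{s}ic theorem, periodic data rigidity}
\subjclass[2020]{37D20, 37C15, 32C05, 37A05}

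\begin{document}

\begin{abstract}
We prove that a local real analytic equation which holds on a set of positive measure, for an arbitrary ergodic measure of an arbitrary real analytic expanding map, holds on an open piece of the smallest union of subnilmanifolds carrying that measure. This is a local and nonlinear form of the hyperplane zeros theorem. We deduce that an irreducible real analytic expanding map of a torus of any dimension, whose Jacobian is not cohomologous to a constant, is determined among irreducible maps, up to iterates and finite covers, by the Jacobians of the periodic orbits in any single horseshoe. The proofs use recurrence, analytic continuation and lattices in nilpotent groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, \emph{analytic} means real analytic, $M$ is a closed connected analytic manifold, and $\TT^n=\RR^n/\ZZ^n$. An analytic map $f:M\to M$ is \emph{expanding} if $\|Df\,v\|\ge\lambda\|v\|$ for all tangent vectors $v$, for some Riemannian metric and some $\lambda>1$. An \emph{analytic subset} of an open set $O$ is a relatively closed set that is locally the zero set of an analytic function. A \emph{variety} is the zero set of an analytic function defined on all of $M$, and $\cV(M)$ is the set of varieties. For a function $\varphi$ on $M$ we write
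$$\varphi^{(k)}=\varphi+\varphi\circ f+\dots+\varphi\circ f^{k-1}.$$
Two functions are \emph{cohomologous} if they differ by $w\circ f-w$ with $w$ continuous. The following statement was conjectured by Lagarias and Wang \cite{LW}, in their work on lattice tilings, and proved by Lawton \cite{La}.

\medskip
\noindent{\it Hyperplane Zeros Theorem:} If $E$ is a linear expanding endomorphism of $\TT^n$, $S\in\cV(\TT^n)$, and $S\subseteq E(S)$, then $S$ is a finite union of translates of subtori.

\begin{rem}
An earlier result of this type is due to Cerveau, Conze and Raugi \cite{CCR}. Analytic subsets of tori that are invariant under large groups of automorphisms are studied in \cite[Section 4]{CGHX}, and $C^1$ invariant submanifolds of Anosov systems in \cite{Ze}. In each case the invariant set is given globally.
\end{rem}

This theorem requires a linear map and a globally defined invariant set. The equations that arise in rigidity problems are usually different: they concern a nonlinear map, and they are known to hold only on a small piece of an invariant Cantor set. The purpose of this paper is to prove a hyperplane zeros theorem that applies to them, and to derive its consequences.

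By the theorems of Shub, Franks and Gromov (Appendix A), every expanding map lifts to a finite cover on which it is topologically conjugate to an endomorphism of a nilmanifold. \emph{We always work on such a cover.} Thus we identify $M$, by a homeomorphism, with $\Gamma\backslash N$, where $\Gamma$ is a lattice in a simply connected nilpotent Lie group $N$, and $f$ is induced by an automorphism $E$ of $N$ with $E(\Gamma)\subseteq\Gamma$. We let $\pi:N\to M$ be the projection. The analytic structure on $N$ is always the one pulled back from $M$. So $E$ and the left translations by $\Gamma$ are analytic, but the group operation of $N$ need not be differentiable.

A closed connected subgroup $H\subseteq N$ is \emph{rational} if $H\cap\Gamma$ is cocompact in $H$. A \emph{flat} is a set $Hx$ with $H$ rational and $x\in N$. A \emph{coset} is the image of a flat in $M$, and $\cF(M)$ is the set of finite unions of cosets. For a linear map of $\TT^n$ the cosets are the translates of subtori. For a nonlinear map they are topological submanifolds, which may be fractal. Lemma \ref{lem:hull} shows that for every ergodic $f$-invariant probability measure $\mu$ there is a smallest set
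$$\hull\mu\in\cF(M)$$
of full measure, and that it is the orbit of one periodic coset. We call it the \emph{hull} of $\mu$. Our main result is:

\begin{thm}\label{thm:local}
Let $f$ be an analytic expanding map, $\mu$ an ergodic $f$-invariant probability measure, and $V$ an analytic subset of an open subset of $M$. Then for $\mu$-almost every $x\in V$, the set $V$ contains a neighborhood of $x$ in $\hull\mu$.

In particular, if $\mu$ is not carried by a finite union of proper cosets, then $\mu$ gives measure zero to every analytic subset with empty interior.
\end{thm}

No invariance is assumed of $V$, no conformality or pinching of $f$, and no entropy or regularity of $\mu$. We say that an expanding map of a torus is \emph{totally irreducible} if no power of $E$ preserves a proper nontrivial subtorus. For such a map the last assertion applies to every nonatomic ergodic measure. For a linear map of $\TT^n$ it shows, for example, that if $\hull\mu=\TT^n$ then $\mu$-almost every point has algebraically independent coordinates. The same method gives the global theorem for nonlinear maps:

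\begin{thm}\label{thm:global}
If $f$ is an analytic expanding map, $S\in\cV(M)$, and $S\subseteq f(S)$, then $S$ is a finite union of periodic cosets, each of which is an analytic submanifold of $M$.
\end{thm}

We now turn to rigidity. A \emph{horseshoe} for $f$ is a continuous map $\iota:\Sigma\to M$ with $\iota\circ\sigma=f\circ\iota$, where $(\Sigma,\sigma)$ is an irreducible one-sided subshift of finite type. Its image is the support of an ergodic measure, namely the image of the Parry measure. Hence there is a smallest set $\hull\iota\in\cF(M)$ that contains $\iota(\Sigma)$. If $f$ is totally irreducible, then $\hull\iota=M$ whenever $\iota(\Sigma)$ is infinite, however small its dimension and entropy may be.

\begin{thm}\label{thm:livsic}
Let $\iota$ be a horseshoe for an analytic expanding map $f$ and let $\varphi:M\to\RR$ be analytic. If $\varphi^{(k)}(\iota\omega)=0$ whenever $\sigma^k\omega=\omega$, then the sums $\varphi^{(k)}$ are uniformly bounded on $\hull\iota$. In particular, if $\hull\iota=M$ then $\varphi$ is cohomologous to zero.
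\end{thm}

When $M$ is a torus we call $\varphi$ \emph{degenerate} if, for some $k\ge1$, the function $\varphi^{(k)}$ is cohomologous under $f^k$ to a function that is invariant under translation by a nontrivial $E^k$-invariant subtorus. For totally irreducible $f$ and analytic $\varphi$ this means, by Liv\v sic's theorem, that $\varphi$ is cohomologous to a constant. In the next theorem nothing is assumed about the dimensions, degrees or homotopy classes of the two maps.

\begin{thm}\label{thm:rigid}
For $i=1,2$ let $f_i$ be an analytic expanding map of a torus $M_i$, let $\varphi_i$ be a nondegenerate analytic function on $M_i$, and let $\iota_i:\Sigma\to M_i$ be a horseshoe with $\hull{\iota_i}=M_i$. Assume that
$$\varphi_1^{(k)}(\iota_1\omega)=\varphi_2^{(k)}(\iota_2\omega)\quad\text{whenever }\sigma^k\omega=\omega .$$
Then the hull of $(\iota_1,\iota_2)$ in $M_1\times M_2$ is a finite union of closed connected analytic submanifolds. Each of them is invariant under an iterate of $f_1\times f_2$ and projects onto both $M_1$ and $M_2$ by locally invertible analytic maps. In particular $\dim M_1=\dim M_2$, and for some $k\ge1$ the maps $f_1^k$ and $f_2^k$ have analytically conjugate lifts to finite covers.
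\end{thm}

\begin{cor}\label{cor:jac}
Let $f_1,f_2$ be totally irreducible analytic expanding maps of tori, and assume that $\log|\det Df_1|$ is not cohomologous to a constant. Let $\iota_1,\iota_2$ be horseshoes for $f_1,f_2$ on the same $\Sigma$, with $\iota_1(\Sigma)$ infinite, such that
$$|\det Df_1^k(\iota_1\omega)|=|\det Df_2^k(\iota_2\omega)|\quad\text{whenever }\sigma^k\omega=\omega .$$
Then the conclusions of Theorem \ref{thm:rigid} hold. If moreover $\iota_2=h\circ\iota_1$ for a topological conjugacy $h$ from $f_1$ to $f_2$, then $h$ is an analytic diffeomorphism.
\end{cor}

\begin{rem}
Shub and Sullivan \cite{SS} proved that the multipliers of all periodic orbits determine a smooth expanding circle map. Gogolev and Rodriguez Hertz \cite{GRH} extended this to higher dimensions, for maps that are assumed to be topologically conjugate and to have equal Jacobians at \emph{all} corresponding periodic orbits. In the analytic category, Corollary \ref{cor:jac} replaces both assumptions by data on one Cantor set. For conjugate maps of arbitrary nilmanifolds, Corollary \ref{cor:nil} shows that their hypothesis on Jacobians need only be checked on one horseshoe whose hull is $M$.

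Rigidity on a Cantor set is classical for conformal repellers \cite{Su,MPU}, and local conjugacies of one-dimensional complex maps are extended to global correspondences in \cite{BE,In}. Our maps need not be conformal. The Liv\v sic theorem of \cite{DM} applies to H\"older functions, but requires a positive proportion of all periodic orbits.
\end{rem}

\begin{rem}
Analyticity cannot be weakened to $C^\infty$ in Theorem \ref{thm:livsic} or in Corollary \ref{cor:jac}, because a smooth function or map can be altered away from the horseshoe. The hypothesis on the Jacobian is also needed when $n\ge2$. Composing $E$ with an analytic volume preserving diffeomorphism close to the identity preserves all Jacobians, but it can change the eigenvalues at a fixed point. Lawton also states his theorem for analytic subsets that are not varieties, and Theorem \ref{thm:global} makes no claim about those.
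\end{rem}

The rest of the paper is organized as follows. Section 2 uses no analyticity. It shows that the maps which return a set to itself generate, after taking a closure, all translations along a flat. Section 3 continues a recurrent analytic germ to a closed submanifold of $N$, applies Section 2 to its stabilizer, and proves Theorem \ref{thm:local}. Section 4 proves Theorem \ref{thm:global}. Section 5 applies Section 3 to the cohomological equation and proves Theorem \ref{thm:livsic}. Section 6 proves Theorem \ref{thm:rigid} and its corollaries. The appendices state the known results that we use.

\section{Recurrence Properties of Flats}

Let $\rho$ be the distance on $N$ given by the metric pulled back from $M$. Closed bounded sets are compact, and $E^{-1}$ multiplies distances by at most $\lambda^{-1}$. We regard each element of $N$ as a left translation. Let $G$ be the group of analytic diffeomorphisms of $N$ generated by $\Gamma$ and $E$. It is countable and permutes the flats. Its subgroup of translations is
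$$G\cap N=\bigcup_{j\ge0}E^{-j}(\Gamma).$$
Since $\Gamma$ has finite index in $E^{-j}(\Gamma)$, every element of $G\cap N$ has a positive power in $\Gamma$.

A \emph{lift of degree} $k\ge1$ is a map $g=\gamma E^k$ with $\gamma\in\Gamma$. These are the lifts of $f^k$. The inverse of $g$ multiplies distances by at most $\lambda^{-k}$, so $g$ has a unique fixed point, which attracts all backward orbits.

\begin{defin}
Let $G'$ be a subgroup of $G$. A point $x\in N$ is \emph{$G'$-recurrent} if there are lifts $g_j\in G'$, with degrees tending to infinity, such that the sequence $g_jx$ is bounded.
\end{defin}

\begin{lem}\label{lem:group}
Let $G'\subseteq G$ be a subgroup that contains a lift $g$, let $p$ be the fixed point of $g$, and let $H'$ be the closure of $G'\cap N$ in $N$. Then:
\begin{enumerate}
\item $H'$ is connected and rational, and $G'\cap\Gamma$ is cocompact in $H'$,
\item the flat $H'p$ is invariant under $G'$,
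\item every $G'$-recurrent point lies in $H'p$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G'$ normalizes $H'$, and hence its identity component, which is open in $H'$. For $a\in H'$ the translation $g^{-j}ag^j$ sends $p$ to $g^{-j}(ap)$, which tends to $p$. So $g^{-j}ag^j$ tends to the identity and lies in the identity component for large $j$. Therefore $a$ does too, and $H'$ is connected.

By (A2), a closed connected subgroup that contains $G'\cap\Gamma$ contains all roots of its elements. Hence it contains $G'\cap N$, and so it contains $H'$. Now (A3) gives (1).

Let $g'\in G'$. Commutators in $G$ are translations, so $g'gg'^{-1}=ag$ with $a\in H'$. This map preserves the closed set $H'p$, and all of its backward orbits converge to $g'p$. Therefore $g'p\in H'p$ and $g'(H'p)=H'g'p=H'p$. This proves (2).

If $x$ is $G'$-recurrent and $g_j$ has degree $k_j$, then (2) gives
$$\rho(x,H'p)\le\lambda^{-k_j}\rho(g_jx,H'p)\longrightarrow0 ,$$
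which proves (3).
\end{proof}

Let $\mu$ be an ergodic $f$-invariant probability measure, and let $\tmu$ be the $\Gamma$-invariant measure on $N$ that locally equals $\mu$. Since $\mu$ is invariant, lifts send sets of positive measure to sets of positive measure. Poincar\'e recurrence takes the following form.
\begin{equation}\label{eq:rec}
\parbox{0.85\textwidth}{If $A\subseteq N$ is a Borel set, then for $\tmu$-almost every $x\in A$ there are lifts $g$ of arbitrarily large degree with $gx\in A$.}
\end{equation}

A \emph{$\mu$-flat} is a flat of positive measure whose dimension is least among all such flats. By (A4), the intersection of two distinct $\mu$-flats is empty or a flat of smaller dimension, so it is null. Hence there are only countably many $\mu$-flats. For a $\mu$-flat $P$, let $P^\circ$ be the set of its points that lie on no other $\mu$-flat. Then $P\setminus P^\circ$ is null. Lifts send $\mu$-flats to $\mu$-flats, so
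\begin{equation}\label{eq:pres}
\text{if $g$ is a lift, $x\in P$ and $gx\in P^\circ$, then $gP=P$.}
\end{equation}

\begin{lem}\label{lem:hull}
If $P$ is a $\mu$-flat then $C=\pi(P)$ is periodic under $f$, and $\hull\mu:=\bigcup_{i\ge0}f^i(C)$ is the smallest element of $\cF(M)$ of full measure. The $\mu$-flats form a locally finite family whose union is $\pi^{-1}\hull\mu$.
\end{lem}

\begin{proof}
By \eqref{eq:rec} and \eqref{eq:pres}, some lift preserves $P$, so $C$ is periodic. Its orbit is forward invariant and has positive measure, so by ergodicity it has full measure.

Suppose that $Y\in\cF(M)$ has full measure and that $P'$ is a $\mu$-flat. The set $\pi^{-1}(Y)$ is a countable union of flats, and one of them meets $P'$ in a set of positive measure. By minimality of dimension it contains $P'$. Hence $\hull\mu\subseteq Y$. Taking $Y=\hull\mu$ shows that the $\mu$-flats are the $\Gamma$-translates of the finitely many flats needed to cover the cosets $f^i(C)$. They form a locally finite family by (A5).
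\end{proof}

\begin{lem}\label{lem:dense}
Let $P=Hx$ be a $\mu$-flat and let $G'\subseteq G$ be a subgroup that preserves $P$. If the set of $G'$-recurrent points of $P$ is not null, then $G'\cap N$ is dense in $H$ and $G'\cap\Gamma$ is cocompact in $H$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:group}. A translation that preserves $P$ lies in $H$, so $H'\subseteq H$. The flat $H'p$ has positive measure, so $\dim H'\ge\dim H$. Therefore $H'=H$.
\end{proof}

\section{Continuation of Recurrent Analytic Germs}

A submanifold of $N$ is called \emph{closed} if it is a closed subset of $N$. By the identity theorem, two connected closed analytic submanifolds that have the same germ at some point are equal.

\begin{lem}\label{lem:spread}
Let $V_0\subseteq N$ be an analytic submanifold and let $x\in V_0$. Assume that there are points $x_j\in V_0$ and lifts $g_j$, with degrees tending to infinity, such that $x_j\to x$, $g_jx_j\to x$, and $g_j$ maps the germ of $V_0$ at $x_j$ onto the germ of $V_0$ at $g_jx_j$. Then there is a connected closed analytic submanifold $W$ of $N$ that coincides with $V_0$ near $x$. Moreover, $W\subseteq\bigcup_{i\ge0}g_j^{\,i}(V_0)$ for some $j$.
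\end{lem}

\begin{proof}
Choose a bounded open neighborhood $B$ of $x$ such that $V_1=V_0\cap B$ is connected and closed in $B$. Let $g=g_j$ with $j$ large. The set $g^{-1}(\overline B)$ contains $x_j$ and has small diameter, so it lies in $B$. The connected submanifold $g^{-1}V_1$ of $B$ has the same germ as $V_1$ at $x_j$. The identity theorem shows that $g^{-1}V_1\subseteq V_1$. Since the dimensions agree, $g^{-1}V_1$ is open in $V_1$.

The fixed point $p$ of $g$ is the limit of $g^{-i}x$. So it lies in $V_1$, and hence in $g^{-1}V_1$. Choose an open ball $B'$ centered at $p$ with $V_1\cap B'\subseteq g^{-1}V_1$, and note that $g^{-1}B'\subseteq B'$. If $y\in B'$ and $g^{-1}y\in V_1$, then $g^{-1}y\in V_1\cap B'$, so $y\in V_1$. By induction, the increasing union
$$W=\bigcup_{i\ge0}g^iV_1$$
satisfies $W\cap B'=V_1\cap B'$. Now $gW=W$, and the sets $g^iB'$ exhaust $N$. Therefore $W$ is a closed analytic submanifold of the same dimension as $V_1$. It is connected, and it contains $V_1$ as an open subset.
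\end{proof}

The next proof starts from a submanifold of least dimension that has positive measure. This is a standard device; compare the real analytic envelope in \cite{AEM}.

\begin{pro}\label{pro:main}
Let $P$ be a $\mu$-flat, $V$ an analytic subset of an open subset of $N$, and $A_0\subseteq V\cap P$ a Borel set of positive measure. Then there are a point $x\in A_0$ and a connected closed analytic submanifold $W$ of $N$ such that $P\subseteq W$ and the germ of $W$ at $x$ is contained in $V$.
\end{pro}

\begin{proof}
By (B1), $V$ is a countable union of analytic submanifolds. Among the analytic submanifolds $V_0\subseteq V$ with $\tmu(V_0\cap A_0)>0$, choose one of least dimension.

For $g\in G$, let $Y_g$ be the set of points of $V_0\cap g^{-1}V_0$ at which the germs of $V_0$ and $g^{-1}V_0$ differ. Near such a point, $V_0\cap g^{-1}V_0$ is a proper analytic subset of a connected open piece of $V_0$. By (B1), $Y_g$ is covered by countably many submanifolds of $V_0$ of smaller dimension, so $\tmu(Y_g\cap A_0)=0$. Since $G$ is countable, the set
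$$A_1=(A_0\cap V_0\cap P^\circ)\setminus\bigcup_{g\in G}Y_g$$
has positive measure. Every lift $g$ that sends a point $y\in A_1$ into $A_1$ maps the germ of $V_0$ at $y$ onto the germ of $V_0$ at $gy$. By \eqref{eq:pres} it also preserves $P$.

Choose $x\in A_1$ all of whose neighborhoods meet $A_1$ in positive measure. Apply \eqref{eq:rec} to the intersections of $A_1$ with balls shrinking to $x$. This produces the points and lifts required by Lemma \ref{lem:spread}. Let $W$ be the resulting submanifold. Let $A$ be the intersection of $A_1$ with a bounded open neighborhood of $x$ in which $W$ and $V_0$ coincide.

Let $G'$ be the group of elements of $G$ that preserve both $W$ and $P$. If a lift $g$ sends a point of $A$ into $A$, then $gW$ and $W$ share a germ. So $gW=W$, and $g\in G'$. By \eqref{eq:rec}, almost every point of $A$ is $G'$-recurrent. Write $P=Hx$. Lemma \ref{lem:dense} shows that $W$ is invariant under a dense subgroup of $H$. Since $W$ is closed and contains $x$, it contains $Hx=P$.
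\end{proof}

Only continuity of the translations by $H$ is used in the last step. This is why the argument applies to nonlinear maps, for which $P$ need not be smooth.

\begin{cor}\label{cor:unique}
An analytic function on $N$ that vanishes on a non-null subset of a $\mu$-flat $P$ vanishes on $P$.
\end{cor}

\begin{proof}
Apply Proposition \ref{pro:main} to its zero set. The function vanishes on an open subset of the connected manifold $W$, hence on $W\supseteq P$.
\end{proof}

We now prove Theorem \ref{thm:local}. Let $P$ be a $\mu$-flat, and let $A_0$ be the set of points of $\pi^{-1}(V)\cap P$ that have no neighborhood in $P$ contained in $\pi^{-1}(V)$. This is a Borel set, and Proposition \ref{pro:main} shows that it is null. Almost every point of $N$ lies in some $P^\circ$. By Lemma \ref{lem:hull}, the sets $\pi^{-1}\hull\mu$ and $P$ coincide near such a point. The theorem follows. \qed

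\section{Invariant Varieties}

If $S$ is the zero set of $\psi$, then $f^{-1}(S)$ is the zero set of $\psi\circ f$, and $f(S)$ is the zero set of $y\mapsto\prod_{f(x)=y}\psi(x)$. So $f$ and $f^{-1}$ act on $\cV(M)$. The first assertion of the following lemma is Lawton's stationarity argument \cite[Section 2]{La}.

\begin{lem}\label{lem:stat}
If $S\in\cV(M)$ and $S\subseteq f(S)$, then $S=f(S)$, and $f$ permutes the irreducible components of $S$.
\end{lem}

\begin{proof}
The varieties $S_k=\bigcap_{j=0}^kf^{-j}(S)$ decrease and satisfy $f(S_{k+1})=f(S)\cap S_k=S_k$. By (B2), $S_{k+1}=S_k$ for some $k$. Applying $f^k$ gives $S_1=S_0$, that is, $f(S)\subseteq S$.

The image of an irreducible variety is irreducible, and the images of the components cover $S$. Hence every component is the image of a component. Since there are finitely many components, they are permuted.
\end{proof}

We now prove Theorem \ref{thm:global}. After replacing $f$ by an iterate we may assume that $S$ is irreducible and that $f(S)=S$. We may also assume that $d=\dim S\ge1$. By (B2) and (B3), it suffices to find a coset in $S$ that is an analytic submanifold of dimension $d$.

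Triangulate $S$ as in (B4). Let $Z$ be the $(d-1)$-skeleton and let $R=S\setminus Z$. Then $R$ is open in $S$ and is an analytic submanifold of dimension $d$. The polyhedron $Z$ is a retract of an open neighborhood $U$ in $M$. After shrinking $U$, the retraction lifts to a continuous map $r:\pi^{-1}(U)\to\pi^{-1}(Z)$ that moves points by a bounded distance.

Let $D$ be a small closed $d$-dimensional disc in $\pi^{-1}(R)$. If $E^kD\subseteq\pi^{-1}(U)$, then $r\circ E^k$ maps $D$ into a space of dimension less than $d$, with fibers of diameter $O(\lambda^{-k})$. By (B5) this is impossible for large $k$. Fix a compact neighborhood $U'\subseteq U$ of $Z$. It follows that the points $x\in\pi^{-1}(R)$ with $f^k\pi(x)\notin U'$ for infinitely many $k$ form a dense $G_\delta$ subset of $\pi^{-1}(R)$.

Let $x$ be such a point. There are lifts $h_j$, of strictly increasing degrees, such that $y_j=h_jx$ converges to a point $y\in\pi^{-1}(R)$. For $i<j$ the map $h_jh_i^{-1}$ is a lift, so it maps $\pi^{-1}(S)$ into itself. For large $i$ it therefore maps the germ of $\pi^{-1}(R)$ at $y_i$ onto the germ at $y_j$. Apply Lemma \ref{lem:spread} with the points $y_j$ and the lifts $h_{2j}h_j^{-1}$. We obtain a connected closed analytic submanifold $W\subseteq\pi^{-1}(S)$, of dimension $d$, that coincides with $\pi^{-1}(R)$ near $y$.

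Let $G'$ be the stabilizer of $W$ in $G$, and fix a large $i$. Then $G'$ contains $h_jh_i^{-1}$ for all $j>i$, so $y_i$ is $G'$-recurrent. By Lemma \ref{lem:group}, $y_i$ lies in a flat $P=H'p$, where $p$ is the fixed point of a lift and $H'$ preserves $W$. Hence $P\subseteq W$ and $x\in h_i^{-1}P$.

There are only countably many rational subgroups and countably many lifts. So only countably many sets $h_i^{-1}P$ arise as $x$ varies. They are closed, and by Baire's theorem one of them contains a nonempty open subset of $\pi^{-1}(R)$. For this one, $\dim P\ge d$. By invariance of domain, $P$ is open as well as closed in the corresponding $W$, so $P=W$. By (A5), $\pi(P)$ is a compact analytic submanifold of $M$ of dimension $d$, and it is contained in $S$. \qed

\section{The Cohomological Equation on a Horseshoe}

Let $\iota:\Sigma\to M$ be a horseshoe, $m$ the Parry measure on $\Sigma$, and $\mu=\iota_*m$. The measure $m$ is ergodic and has full support, so $\hull\iota=\hull\mu$. We use the same letter for a function on $M$ and its pullback to $N$.

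We shall use the following series. Let $g$ be a lift with fixed point $p$, and let $\psi$ be an analytic function on $N$ with $\psi(p)=0$. Put
\begin{equation}\label{eq:series}
\Phi(x)=\sum_{j\ge1}\psi(g^{-j}x),\qquad\text{so that}\qquad \Phi\circ g-\Phi=\psi .
\end{equation}
The series converges uniformly on a complex neighborhood of $p$, because $g^{-1}$ is a contraction there. The functional equation then shows that $\Phi$ is analytic on all of $N$. On the circle, series of this kind are the basic tool of \cite{GS,RS}.

\begin{pro}\label{pro:cob}
Under the hypotheses of Theorem \ref{thm:livsic}, there are a $\mu$-flat $P=Hx$, a cocompact subgroup $\Lambda\subseteq H\cap\Gamma$ of $H$, a lift $g$ of some degree $l$ with $gP=P$, and a continuous $\Lambda$-invariant function $w$ on $P$ such that
$$\varphi^{(l)}=w\circ g-w\quad\text{on }P .$$
\end{pro}

\begin{proof}
The map $\iota$ is H\"older continuous. Indeed, if two sequences agree in their first $j$ symbols, then uniform continuity keeps the orbits of their images close for $j-O(1)$ steps, so the images are at distance $O(\lambda^{-j})$. By Liv\v sic's theorem (A6) there is a continuous function $u$ on $\Sigma$ with $\varphi\circ\iota=u\circ\sigma-u$.

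Choose a periodic sequence $\omega_0$, of period $k$, and a point $p_0$ above $\iota\omega_0$. Let $g_0$ be the lift of degree $k$ that fixes $p_0$. Since $\varphi^{(k)}(p_0)=0$, formula \eqref{eq:series} with $g=g_0$ and $\psi=\varphi^{(k)}$ defines an analytic function $\Phi$ on $N$.

Let $X$ be a small cylinder around $\omega_0$, and let $\tilde\iota:X\to N$ be the continuous lift of $\iota$ with values near $p_0$. Let $\tau:X\to X$ be the map that prefixes one period of $\omega_0$. Then $\tilde\iota\circ\tau=g_0^{-1}\circ\tilde\iota$ and $u-u\circ\tau=\varphi^{(k)}\circ\iota\circ\tau$. Summing along the orbits of $\tau$, which converge to $\omega_0$, gives
\begin{equation}\label{eq:u}
u=u(\omega_0)+\Phi\circ\tilde\iota\quad\text{on }X .
\end{equation}

Choose a $\mu$-flat $P$ such that $X_0=\tilde\iota^{-1}(P^\circ)$ has positive $m$-measure. For a lift $g$ of degree $l$ put
$$X(g)=\{\omega\in X_0:\ \sigma^l\omega\in X_0,\ \tilde\iota(\sigma^l\omega)=g\,\tilde\iota(\omega)\},$$
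and call $g$ a \emph{return} if $m(X(g))>0$. If $g$ is a return, then $gP=P$ by \eqref{eq:pres}. By \eqref{eq:u}, the analytic function $\Phi\circ g-\Phi-\varphi^{(l)}$ vanishes on $\tilde\iota(X(g))$, which is a non-null subset of $P$. Corollary \ref{cor:unique} gives
\begin{equation}\label{eq:ret}
\Phi\circ g-\Phi=\varphi^{(l)}\quad\text{on }P,\text{ for every return }g\text{ of degree }l .
\end{equation}

It remains to show that $\Phi|_P$ is periodic. Let $\widehat G$ be the group of homeomorphisms of $N\times\RR$ generated by
$$\widehat\gamma(x,t)=(\gamma x,t)\quad(\gamma\in\Gamma),\qquad \widehat E(x,t)=(Ex,\,t+\varphi(x)).$$
It maps onto $G$. The relation $\widehat E\,\widehat\gamma=\widehat{E(\gamma)}\,\widehat E$ shows that every element has the form $\widehat E^{-a}\,\widehat{\gamma'}\,\widehat E^{\,b}$ with $a,b\ge0$. If such an element lies above $\gamma\in\Gamma$, then $a=b$ and $\gamma'=E^a(\gamma)$, so the element equals $\widehat\gamma$.

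Let $G'\subseteq G$ be the image of the stabilizer in $\widehat G$ of the graph of $\Phi|_P$. It preserves $P$, and by \eqref{eq:ret} it contains every return. By Poincar\'e recurrence for $m$, almost every $\omega\in X_0$ lies in $X(g)$ for returns $g$ of arbitrarily large degree. For such $\omega$ the point $\tilde\iota(\omega)$ is $G'$-recurrent. By Lemma \ref{lem:dense}, $\Lambda=G'\cap\Gamma$ is cocompact in $H$. For $\gamma\in\Lambda$ the map $\widehat\gamma$ preserves the graph of $\Phi|_P$, which means that $\Phi(\gamma x)=\Phi(x)$ on $P$. We take $w=\Phi|_P$ and let $g$ be any return.
\end{proof}

Theorem \ref{thm:livsic} follows. The function $w$ is bounded, because $\Lambda\backslash P$ is compact. Hence $\varphi^{(jl)}=w\circ g^j-w$ is bounded on $P$, uniformly in $j$. Since $\hull\iota$ is the finite orbit of $\pi(P)$, all the sums $\varphi^{(k)}$ are uniformly bounded on $\hull\iota$. In particular $\varphi$ has sum zero over every periodic orbit in $\hull\iota$. If $\hull\iota=M$, then (A6) shows that $\varphi$ is cohomologous to zero. \qed

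\begin{cor}\label{cor:nil}
Let $h$ be a topological conjugacy between analytic expanding maps $f_1$ and $f_2$, and let $\varphi_1,\varphi_2$ be analytic functions. If $\varphi_1$ and $\varphi_2\circ h$ have equal sums over the periodic orbits of one horseshoe $\iota$ with $\hull\iota=M_1$, then they have equal sums over all periodic orbits.
\end{cor}

\begin{proof}
Use $h$ to identify both manifolds with the same $\Gamma\backslash N$. The graph of $h$ is then the diagonal, which is a coset, and it is the hull of $(\iota,h\circ\iota)$. Apply Theorem \ref{thm:livsic} to $f_1\times f_2$ and the function $\varphi_1(x)-\varphi_2(y)$.
\end{proof}

\section{Rigidity on Tori}

In this section $N=\RR^n$ and $\Gamma=\ZZ^n$, and we use additive notation. Recall that translations by $\ZZ^n$ are analytic, while other translations are in general only continuous. For an analytic function $\varphi$ on $M$ define the analytic functions
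$$\Phi(x)=\sum_{j\ge1}\bigl(\varphi(E^{-j}x)-\varphi(0)\bigr),\qquad \Delta_\ell(x)=\Phi(x+\ell)-\Phi(x)\quad(\ell\in\ZZ^n).$$
The $\Delta_\ell$ will play the role of the matching functions of \cite{GRH}. The first half of the next proof adapts the construction in \cite[Section 4]{GRH}. Our functions live on the universal cover, so the leaves may be irrational subspaces. The second half deals with this possibility.

\begin{lem}\label{lem:span}
If $\varphi$ is nondegenerate and $q\ge1$ is an integer, then at every point the differentials $d\Delta_\ell$, $\ell\in L=q\ZZ^n$, span the cotangent space.
\end{lem}

\begin{proof}
Let $T(x)=\bigcap_{\ell\in L}\ker d\Delta_\ell(x)$. For $\ell,\ell'\in L$ we have
$$\Delta_\ell(x+\ell')=\Delta_{\ell+\ell'}(x)-\Delta_{\ell'}(x),\qquad \Delta_{E\ell}(Ex)=\Delta_\ell(x).$$
Hence $T$ is invariant under translation by $L$, and $T(Ex)\subseteq DE\,T(x)$. The set where $\dim T$ is least is therefore nonempty, open, $L$-invariant and forward invariant under $E$. Since $E$ is expanding, this set is all of $\RR^n$. So $T$ has constant dimension and is invariant under $E$. It is tangent to a foliation whose leaves are the connected components of the joint level sets of the $\Delta_\ell$.

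This foliation is preserved by $L$ and $E$, hence by translations in the dense subgroup $\bigcup_jE^{-j}L$. Thus, if $Y$ is a leaf, each $\Delta_\ell$ is constant on $Y+t$ for a dense set of $t$. By continuity this holds for all $t$. So all translations permute the leaves. The leaf through $0$ is then a closed connected subgroup, that is, a linear subspace $U$. It satisfies $EU=U$. We must show that $U=\{0\}$.

For $v\in U$ put
$$D_v(x)=\Phi(x+v)-\Phi(x)=\sum_{j\ge1}\bigl(\varphi(E^{-j}(x+v))-\varphi(E^{-j}x)\bigr).$$
Since $\rho(x,x+v)$ is bounded in $x$, the $j$th term is $O(\lambda^{-j})$ uniformly in $x$. It is also periodic under $E^j\ZZ^n$. The identity $\Delta_\ell(x+v)=\Delta_\ell(x)$ says that $D_v$ is $L$-periodic.

We claim that $D_v$ is $\ZZ^n$-periodic. The decreasing groups $L+E^j\ZZ^n$ are constant for $j\ge J$, say. If $a\in E^J\ZZ^n$, then for every $j$ we can write $a=\ell+E^jb$ with $\ell\in L$ and $b\in\ZZ^n$. So
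$$D_v(x+a)=D_v(x+E^jb)=D_v(x)+O(\lambda^{-j}).$$
Therefore every $D_v$ with $v\in U$ is $E^J\ZZ^n$-periodic. The identity
$$D_{Ev}(Ex)=D_v(x)+\varphi(x+v)-\varphi(x)$$
lowers $J$ by one whenever $J\ge1$. This proves the claim.

Let $\cL\varphi(x)$ be the average of $\varphi$ over the preimages of $x\in M$ under $f$. The oscillation of $\cL^j\varphi$ is $O(\lambda^{-j})$, so
$$w(x)=\sum_{j\ge1}\bigl(\cL^j\varphi(x)-\cL^j\varphi(0)\bigr)$$
is continuous and $\ZZ^n$-periodic. Average $D_v(x+a)=D_v(x)$ over representatives $a$ of $\ZZ^n/E^j\ZZ^n$ and let $j\to\infty$. This gives $D_v(x)=w(x+v)-w(x)$. So $\Phi-w$ is invariant under translation by $U$, and the same is true of
$$\varphi+w-w\circ E=(\Phi-w)\circ E-(\Phi-w)+\varphi(0).$$
This function is continuous and periodic. Hence it is invariant under the closure of the image of $U$ in the torus, which is an $E$-invariant subtorus. Since $\varphi$ is nondegenerate, $U=\{0\}$.
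\end{proof}

We now prove Theorem \ref{thm:rigid}. Let $n_i=\dim M_i$. Apply Proposition \ref{pro:cob} to the map $f_1\times f_2$, the horseshoe $(\iota_1,\iota_2)$, and the function $\varphi_1(x)-\varphi_2(y)$. We obtain $P$, $\Lambda$, $w$, and a lift $g$ of degree $l$.

The hull is the finite orbit of $\pi(P)$. Its projection to $M_i$ belongs to $\cF(M_i)$ and contains $\iota_i(\Sigma)$, so it equals $M_i$. The cosets in this orbit have projections of equal dimension. Therefore $P$ projects onto $\RR^{n_i}$ for $i=1,2$.

The fixed point of $g$ lies in $P$. Move it to the origin, and replace $f_i$ by $f_i^l$ and $\varphi_i$ by $\varphi_i^{(l)}$. The new functions are still nondegenerate. Now $g=E_1\times E_2$ is linear, $P$ is a linear subspace, and $\Lambda$ is a lattice in $P$. We have
$$\varphi_1(x)-\varphi_2(y)=w(E_1x,E_2y)-w(x,y),\qquad (x,y)\in P .$$
In particular $\varphi_1(0)=\varphi_2(0)$. Let $\Phi_i$ and $\Delta^i_\ell$ be the functions attached to $\varphi_i$. Summing along backward orbits gives $\Phi_1(x)-\Phi_2(y)=w(x,y)-w(0,0)$ on $P$. Since $w$ is $\Lambda$-invariant,
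\begin{equation}\label{eq:match}
\Delta^1_{\ell_1}(x)=\Delta^2_{\ell_2}(y),\qquad (x,y)\in P,\quad (\ell_1,\ell_2)\in\Lambda .
\end{equation}

The projection of $\Lambda$ to $\ZZ^{n_1}$ spans $\RR^{n_1}$, so it contains some $q\ZZ^{n_1}$. By Lemma \ref{lem:span}, some $n_1$ of the functions on the left of \eqref{eq:match} form an analytic chart at $0$. Hence there is an analytic map $\alpha$, defined near $0$, such that $x=\alpha(y)$ for all $(x,y)\in P$ near the origin. In the same way $y=\beta(x)$ with $\beta$ analytic.

The two linear projections of $P$ are thus injective as well as surjective. So $P$ is the graph of a linear isomorphism $B$, and both $B$ and $B^{-1}$ are analytic near $0$. Since $BE_1=E_2B$ and the $E_i$ are expanding analytic diffeomorphisms, $B$ and $B^{-1}$ are analytic everywhere.

Therefore $C=\pi(P)$ is a compact analytic submanifold whose projections to $M_1$ and $M_2$ are local analytic diffeomorphisms. They are then finite coverings, and the restriction of $g$ induces a map of $C$ that lifts both iterates. Each remaining coset of the hull is the image of $P$ under a product of analytic diffeomorphisms of the two factors, followed by $\pi$. So it has the same properties. \qed

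\medskip
Finally we prove Corollary \ref{cor:jac}. Let $\varphi_i=\log|\det Df_i|$, computed with analytic volume densities. The hull $\hull{\iota_i}$ is the orbit of a periodic coset. By total irreducibility it is either one periodic orbit or all of $M_i$. Hence $\hull{\iota_1}=M_1$, and $\varphi_1$ is nondegenerate by hypothesis.

Suppose that $\hull{\iota_2}$ is a periodic orbit, or that $\varphi_2$ is cohomologous to a constant. In either case $\varphi_1\circ\iota_1$ has the same average $c$ over every periodic orbit of $\Sigma$. Theorem \ref{thm:livsic}, applied to $\varphi_1-c$, then contradicts the hypothesis on $f_1$. So all the hypotheses of Theorem \ref{thm:rigid} hold.

If $\iota_2=h\circ\iota_1$, then the hull of $(\iota_1,\iota_2)$ is the graph of $h$, as in the proof of Corollary \ref{cor:nil}. So this graph is an analytic submanifold whose two projections are local diffeomorphisms. Hence $h$ is an analytic diffeomorphism. \qed

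\section{Appendix A: Expanding Maps and Nilpotent Groups}

\begin{enumerate}
\item[(A1)] An expanding map of a closed connected manifold is topologically conjugate to an affine endomorphism of an infra-nilmanifold \cite{Sh,Gr}; see also \cite{De}. It therefore lifts to a finite cover on which it is conjugate to the map of $\Gamma\backslash N$ induced by $x\mapsto aE_0(x)$, with $E_0$ an automorphism. A right translation that moves the fixed point of this map to the identity turns it into the automorphism $E(x)=aE_0(x)a^{-1}$.
\end{enumerate}
The next four facts concern a simply connected nilpotent Lie group $N$ with a lattice $\Gamma$; see \cite[Chapter II]{Ra}.
\begin{enumerate}
\item[(A2)] The closed connected subgroups of $N$ are the images of the Lie subalgebras under the exponential map, which is a bijection. Such a subgroup contains $a$ whenever it contains a positive power of $a$.
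\item[(A3)] A discrete subgroup is cocompact in the smallest closed connected subgroup that contains it.
\item[(A4)] The rational subgroups correspond to the subalgebras that are defined over $\mathbb Q$ for the rational structure given by $\Gamma$. They form a countable family that is closed under intersection. This family is preserved by $E^{\pm1}$, and by conjugation by any element that has a positive power in $\Gamma$.
\item[(A5)] The $\Gamma$-translates of a flat $Hx$ are pairwise equal or disjoint, since $\gamma Hx\cap Hx\neq\emptyset$ forces $\gamma\in H$. They form a locally finite family, since $(H\cap\Gamma)\backslash H$ is compact.
\end{enumerate}
We also use Liv\v sic's theorem \cite{Li,PP}.
\begin{enumerate}
\item[(A6)] For an irreducible one-sided subshift of finite type, or for an expanding map of a closed connected manifold, a H\"older function whose sums over all periodic orbits vanish is cohomologous to zero.
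\end{enumerate}

\section{Appendix B: Real Analytic Sets}

By Grauert's theorem \cite{Gra}, $M$ embeds analytically in a Euclidean space, so the following results apply to it.
\begin{enumerate}
\item[(B1)] An analytic subset of an analytic manifold is a countable union of analytic submanifolds. If the manifold is connected and the subset is proper, they all have smaller dimension than the manifold \cite{Lo}.
\item[(B2)] Every decreasing sequence in $\cV(M)$ is eventually constant \cite{Fr}. Hence every variety is the union of finitely many irreducible components. A proper subvariety of an irreducible variety has smaller dimension \cite{WB}.
\item[(B3)] A compact analytic submanifold of $M$ is a variety \cite{Ca}.
\item[(B4)] Every variety in $M$ has a finite triangulation whose open simplices are analytic submanifolds \cite{Lo}.
\end{enumerate}
From dimension theory \cite{En} we use the following fact.
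\begin{enumerate}
\item[(B5)] If a compact metric space admits, for every $\varepsilon>0$, a continuous map to a metric space of dimension less than $d$ whose fibers have diameter less than $\varepsilon$, then it has dimension less than $d$.
\end{enumerate}

\end{document}
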